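\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman{*}), ref=(\roman{*})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm*}{Main theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Duality and complementation in the bidual]{Duality and complementation in the bidual for Lipschitz-free spaces with the Radon--Nikod\'ym property}
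\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Lipschitz-free space that has the Radon--Nikod\'ym property and is $1$-complemented in its bidual, but is not isomorphic to a subspace of any separable dual. Thus the two classical necessary conditions for a separable Banach space to be a dual are not sufficient, even up to isomorphism. In the positive direction, we characterise the bounded separable metric spaces whose Lipschitz-free space has a natural predual. Finally, we construct a complemented subspace of a separable dual that is not isomorphic to a dual.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a base point $0$. The real Lipschitz functions on $M$ that vanish at $0$, normed by the least Lipschitz constant, form a Banach space $\Lip_0(M)$. The evaluations $\delta_x$, $x\in M$, generate a closed subspace $\F(M)$ of $\Lip_0(M)^*$, called the \emph{Lipschitz-free space} over $M$. Its dual is $\Lip_0(M)$.

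A basic open problem is to determine when $\F(M)$ is itself a dual space; see \cite[Section~3]{AGP} and \cite{GPPR,Kalton,Weaver}. In the separable case there are two classical obstructions, since a separable dual has the Radon--Nikod\'ym property (RNP) and is $1$-complemented in its bidual. Aliaga, Gartland, Petitjean, and Proch\'azka \cite{AGPP} proved that, for complete $M$, the space $\F(M)$ has the RNP exactly when $M$ is purely $1$-unrectifiable, and that for proper $M$ this already makes $\F(M)$ a dual. Ultrametric spaces are always purely $1$-unrectifiable. For complete separable ultrametric $M$, Abrahamsen, Lima, and Ostrak \cite{ALO} proved that $\F(M)$ is a dual exactly when it is $1$-complemented in its bidual, and that this amounts to spherical completeness of $M$. For other results on complementation of $\F(M)$ in its bidual, see \cite{BGLMPS,CK,CKK}.

So in both of these classes the two classical obstructions are the only ones. Is this true in general? The question makes sense for every separable Banach space, and to our knowledge it has not been answered in that generality either. McCartney and O'Brien \cite{MO}, Bourgain and Delbaen \cite{BD}, and Johnson and Lindenstrauss \cite{JL} found separable spaces with the RNP that do not embed into separable duals, but those spaces are not complemented in their biduals. We show that the answer is negative, even if only an isomorphic embedding is required.

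\begin{mainthm*}
There is a bounded complete separable metric space $M$ such that
\begin{enumerate}
\item $M$ is purely $1$-unrectifiable, so that $\F(M)$ has the RNP and the Schur property;
\item $\F(M)$ is $1$-complemented in $\F(M)^{**}$;
\item $\F(M)$ is not isomorphic to a subspace of a separable dual space.
\end{enumerate}
In particular, $\F(M)$ is not isomorphic to a dual space.
\end{mainthm*}

\noindent
The proof occupies Section~\ref{sec:nondual}. The space $M$ is assembled from closed subsets of the product of an interval and a tree.

In Section~\ref{sec:dual} we show that a topological compactness condition succeeds where complementation fails. Following \cite{GPPR}, an isometric predual of $\F(M)$, for bounded $M$, is called \emph{natural} if $\{\delta_x : x\in M\}$ is closed in the corresponding weak$^*$ topology.

\begin{thm}\label{thm:natural}
Let $M$ be a bounded complete separable metric space. The following are equivalent:
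\begin{enumerate}
\item\label{nat:i} $\F(M)$ has a natural predual;
\item\label{nat:ii} $M$ is purely $1$-unrectifiable and carries a compact Hausdorff topology $\tau$ for which $d$ is lower semicontinuous.
\end{enumerate}
For every $\tau$ as in \ref{nat:ii}, the $\tau$-continuous uniformly locally flat functions in $\Lip_0(M)$ form a natural predual.
\end{thm}

\noindent
Kalton \cite[Theorem~6.2]{Kalton} obtained a predual of this form under the hypothesis that these functions are norming. The point of the theorem is that pure $1$-unrectifiability makes them so. This was known for compact $M$ \cite{AGPP} and for uniformly discrete $M$ \cite{GPPR}. It is asked in \cite{AGP} whether a separable dual $\F(M)$ always has a predual consisting of locally flat functions. Theorem~\ref{thm:natural} gives a positive answer when $M$ is bounded and there is a natural predual. We do not characterise the existence of arbitrary preduals.

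The Main theorem leaves open whether complementation in a \emph{separable} dual is enough for a Banach space to be isomorphic to a dual. In Section~\ref{sec:complemented} we show that it is not. The example is not a Lipschitz-free space.

\begin{thm}\label{thm:complemented}
There is a Banach space $X$ such that $X^{**}$ is separable and $X$ is complemented in $X^{**}$, but $X$ is not isomorphic to a dual space.
\end{thm}

\noindent
As a consequence, a space that is complemented in its bidual need not be $1$-complemented in its bidual under any equivalent norm.

\section{Preliminaries}

All Banach spaces are real, and $B_X$ is the closed unit ball of $X$. A space that is $1$-complemented in some dual space is $1$-complemented in its own bidual. We use two classical theorems on duality.

\begin{thm}[\cite{NP}]\label{thm:NP}
If $Z^*$ is separable, then every nonempty weak$^*$ compact convex subset of $Z^*$ has nonempty weak$^*$ open slices of arbitrarily small diameter.
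\end{thm}

\begin{thm}[\cite{PP}]\label{thm:PP}
Let $X$ be separable, and let $Y$ be a closed subspace of $X^*$ that separates the points of $X$ and consists of norm-attaining functionals. Then $X=Y^*$ canonically and isometrically.
\end{thm}

The following facts can be found in \cite{Weaver}. A $1$-Lipschitz map from $M$ to a Banach space that vanishes at $0$ extends to a linear contraction on $\F(M)$. If $0\in K\subset M$, then $\F(K)$ is isometrically a subspace of $\F(M)$, with equality if $K$ is dense. We identify $\F(K)^{**}$ with $\F(K)^{\perp\perp}\subset\F(M)^{**}$. The \emph{metric sum} of pointed spaces $M_n$ is obtained by gluing their base points and putting $d(x,y)=d(x,0)+d(0,y)$ for points in different summands. Its Lipschitz-free space is the $\ell_1$-sum of the spaces $\F(M_n)$.

\subsection{Preliminaries on purely $1$-unrectifiable spaces.}
A metric space $M$ is \emph{purely $1$-unrectifiable} if it contains no bi-Lipschitz copy of a compact subset of $\R$ of positive measure. Equivalently, every Lipschitz image in $M$ of a subset of $\R$ has one-dimensional Hausdorff measure zero (see \cite{AGPP,Kirchheim}).

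A function $f$ is \emph{uniformly locally flat} if for each $\eta>0$ there is $r>0$ such that $|f(x)-f(y)|\le\eta\, d(x,y)$ whenever $d(x,y)\le r$. For bounded $M$, such functions form a closed subspace $\lip_0^u(M)$ of $\Lip_0(M)$.

\begin{thm}[{\cite[Theorems~B and~C]{AGPP}}]\label{thm:AGPP}
For complete $M$, each of the RNP and the Schur property of $\F(M)$ is equivalent to pure $1$-unrectifiability of $M$. If $M$ is compact and purely $1$-unrectifiable, then $\F(M)=\lip_0^u(M)^*$ canonically and isometrically.
\end{thm}

Let $\mathcal{T}(M)$ be the norm closure in $\F(M)^{**}$ of the union of the spaces $\F(K)^{**}$, where $K$ ranges over the compact subsets of $M$ containing $0$. This is a linear subspace containing $\F(M)$.

\begin{lem}\label{lem:tightproj}
If $M$ is purely $1$-unrectifiable, then $\F(M)$ is $1$-complemented in $\mathcal{T}(M)$.
\end{lem}

\begin{proof}
For compact $K\ni0$, restriction to $\lip_0^u(K)$ defines a contractive projection $P_K\colon\F(K)^{**}\to\F(K)$, by Theorem~\ref{thm:AGPP}. Let $K\subset K'$ and $z\in\F(K)^{**}$. If $f\in\lip_0^u(K')$, then $f|_K\in\lip_0^u(K)$, so
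\[
\langle P_{K'}z,f\rangle=z(f|_K)=\langle P_Kz,f\rangle .
\]
Hence $P_{K'}z=P_Kz$. The maps $P_K$ therefore define one linear contraction on the union of their domains, and it extends to $\mathcal{T}(M)$.
\end{proof}

\subsection{Preliminaries on lower semicontinuous metrics.}
A metric on a topological space $K$ is \emph{lower semicontinuous} if it is so as a function on $K\times K$. We need the following extension theorem of Matou\v{s}kov\'a.

\begin{thm}[\cite{Mat}]\label{thm:Mat}
Let $K$ be a compact Hausdorff space with a lower semicontinuous metric. Every continuous $1$-Lipschitz real function on a closed subset of $K$ has a continuous $1$-Lipschitz extension to $K$.
\end{thm}

\section{Non-dual Lipschitz-free spaces that are $1$-complemented in their biduals}\label{sec:nondual}

We prove the following quantitative statement.

\begin{thm}\label{thm:quant}
For each $\eps\in(0,1]$ there is a complete separable purely $1$-unrectifiable space $M_\eps$ of diameter at most $3$ with the following properties:
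\begin{enumerate}
\item\label{q:i} $\F(M_\eps)$ is $1$-complemented in its bidual;
\item\label{q:ii} if $Z^*$ is separable and a linear map $T\colon\F(M_\eps)\to Z^*$ satisfies $c\|\mu\|\le\|T\mu\|\le\|\mu\|$ for all $\mu$, then $c\le2\eps$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of the Main theorem]
Let $M$ be the metric sum of the spaces $M_{1/n}$, $n\in\N$. It is bounded, complete, separable, and purely $1$-unrectifiable. By~\ref{q:i}, the space $\F(M)=(\bigoplus_n\F(M_{1/n}))_{\ell_1}$ is $1$-complemented in the dual space $(\bigoplus_n\F(M_{1/n})^{**})_{\ell_1}$, and hence in its own bidual. By~\ref{q:ii}, it does not embed into a separable dual.
\end{proof}

We now fix $\eps$ and construct $M_\eps$. Its properties are established in Lemma~\ref{lem:p1u} and Propositions~\ref{prop:noembed} and~\ref{prop:compl}.

The space has two ingredients. The first is a tree whose vertices are the finite walks to the right in $[0,1]$. The distance between two walks is the distance between their endpoints plus $\eps$ times their distance in the tree. This gives~\ref{q:ii}. It is a metric relative of the examples in \cite{JL,MO}, where a norm coming from $L_1$ or from a dyadic tree is perturbed by a small $\ell_1$-norm. The second ingredient is a countable set attached to each vertex, rich enough to approximate the endpoints of all continuations of the walk. These sets give~\ref{q:i}. They are the horizontal sections of the planar set in the next lemma.

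Let $D$ denote the set of dyadic rationals in $[0,1]$.

\begin{lem}\label{lem:Sigma}
There is a compact set $\Sigma\subset[0,1]^2$, with sections $S(h)=\{s:(s,h)\in\Sigma\}$, such that
\begin{enumerate}[label=(\alph*),ref=(\alph*)]
\item\label{S:a} $h\in S(h)$ for all $h\in[0,1]$;
\item\label{S:b} if $h\le h'$ are in $D$ and $s\in S(h')$, then $\dist(s,S(h))\le\frac\eps2(h'-h)$;
\item\label{S:c} $\Sigma$ is covered by countably many sets $\{(\varphi(h),h):h\in\R\}$, where each $\varphi$ is $1$-Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
For $q\in D\setminus\{0\}$, let $\nu(q)$ be the power of $2$ for which $q/\nu(q)$ is an odd integer, and put $q^-=q-\nu(q)$. Then $q^-=0$ or $\nu(q^-)\ge2\nu(q)$. Let $L=4/\eps$ and $t_q=q-L\nu(q)$. Define functions $\varphi_q\colon\R\to[0,q]$ recursively by $\varphi_0=0$ and
\[
\varphi_q(h)=\varphi_{q^-}(h)+\min\bigl\{\nu(q),\tfrac\eps2(h-t_q)^+\bigr\}.
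\]
We claim that $\varphi_q$ is $\frac\eps2$-Lipschitz and equals $q$ on $[q-L\nu(q)/2,\infty)$. If $q^-\neq0$, then $t_q\ge q^--L\nu(q^-)/2$. So, by induction, the first summand is constantly $q^-$ on $[t_q,\infty)$, and this is also true if $q^-=0$. The second summand vanishes on $(-\infty,t_q]$ and equals $\nu(q)$ on $[q-L\nu(q)/2,\infty)$. The claim follows. In particular, $\varphi_q(q)=q$. Put
\[
\Sigma=\{(h,h):h\in[0,1]\}\cup\{(\varphi_q(h),h):q\in D,\ 0\le h\le q\}.
\]
Properties \ref{S:a} and \ref{S:c} are clear. In \ref{S:b} we can write $s=\varphi_q(h')$ with $q\ge h'$, taking $q=h'$ if $s=h'$. Then $\varphi_q(h)\in S(h)$ is close enough to $s$.

It remains to check compactness. If $h<t_q$, then $h<q^-$ and $\varphi_q(h)=\varphi_{q^-}(h)$. Hence $\Sigma$ is the union of the diagonal and the compact arcs
\[
\{(\varphi_q(h),h):\max\{0,t_q\}\le h\le q\},\qquad q\in D\setminus\{0\}.
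\]
On such an arc both coordinates lie in $[t_q,q]$, so they differ by at most $L\nu(q)$. Thus each neighbourhood of the diagonal contains all but finitely many of the arcs, and $\Sigma$ is compact.
\end{proof}

Let $V$ be the set of finite sequences $v=(\ell_1,\dots,\ell_k)$, $k\ge0$, with entries in $\{1,\frac12,\frac14,\dots\}$ and with $|v|:=\ell_1+\dots+\ell_k\le1$. Write $v\preceq w$ if $v$ is an initial segment of $w$, and let $v\wedge w$ be the longest common initial segment of $v$ and $w$. The tree metric on $V$ is
\[
\rho(v,w)=|v|+|w|-2|v\wedge w|.
\]
A \emph{subtree} is a nonempty subset of $V$ closed under taking initial segments.

\begin{defn}
Let $N=\{(s,v):v\in V,\ s\in S(|v|)\}$, with base point $(0,\emptyset)$ and metric
\[
d\bigl((s,v),(t,w)\bigr)=|s-t|+\eps\rho(v,w).
\]
We let $M_\eps$ be the completion of $N$.
\end{defn}

Clearly $M_\eps$ is separable and has diameter at most $3$.

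\begin{lem}\label{lem:p1u}
The space $M_\eps$ is purely $1$-unrectifiable.
\end{lem}

\begin{proof}
Let $\ell(u)$ be the last entry of $u\in V\setminus\{\emptyset\}$. The map $v\mapsto\sum_{\emptyset\ne u\preceq v}\ell(u)e_u$ embeds $(V,\rho)$ isometrically into $\ell_1(V\setminus\{\emptyset\})$, and the image of $v$ has norm $|v|$. So $M_\eps$ is the closure of $N$ in $\R\oplus\ell_1$, normed by $|s|+\eps\|\omega\|$. Every $(s,\omega)\in M_\eps$ satisfies $(s,\|\omega\|)\in\Sigma$ and $\omega_u\in\{0,\ell(u)\}$ for all $u$.

Let $A\subset\R$ be compact and of positive measure, and let $\gamma=(\sigma,\omega)\colon A\to M_\eps$ be Lipschitz. Extend $\gamma$ to a Lipschitz map $\R\to\R\oplus\ell_1$. The extension is differentiable almost everywhere, because $\ell_1$ has the RNP. By Lemma~\ref{lem:Sigma}~\ref{S:c}, $A$ is a countable union of sets
\[
A_\varphi=\{t\in A:\sigma(t)=\varphi(\|\omega(t)\|)\}
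\]
with $\varphi$ $1$-Lipschitz. Choose a point $t$ of differentiability that is a non-isolated point of some $A_\varphi$. Each coordinate of $\omega$ is locally constant on $A$, so $\omega'(t)=0$. As $t'\to t$ in $A_\varphi$, we get
\[
|\sigma(t')-\sigma(t)|\le\|\omega(t')-\omega(t)\|=o(|t'-t|).
\]
Hence $\gamma$ is not bi-Lipschitz on $A$.
\end{proof}

\begin{prop}\label{prop:noembed}
The space $M_\eps$ satisfies Theorem~\ref{thm:quant}~\ref{q:ii}.
\end{prop}

\begin{proof}
Suppose that $\theta:=2c-4\eps>0$. We define a decreasing transfinite sequence of weak$^*$ compact convex sets. Let $K_0=2B_{Z^*}$, take intersections at limit ordinals, and let $K_{\alpha+1}$ be the weak$^*$ closed convex hull of
\[
\bigl\{\tfrac12(\xi+\zeta):\xi,\zeta\in K_\alpha,\ \|\xi-\zeta\|\ge\theta\bigr\}.
\]
A slice of $K_\alpha$ that contains such a midpoint also contains $\xi$ or $\zeta$. So $K_{\alpha+1}$ misses every weak$^*$ open slice of $K_\alpha$ of diameter less than $\theta/2$. By Theorem~\ref{thm:NP}, the sequence decreases strictly until it reaches the empty set.

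For $v\in V$, put $\hat v=(|v|,v)\in N$ and $g(v)=T\delta_{\hat v}$. Call $(v,\ell)$ \emph{admissible} if $\ell\in\{1,\frac12,\frac14,\dots\}$ and $|v|+\ell\le1$. For such a pair, let $A(v,\ell)$ be the weak$^*$ closure of
\[
\Bigl\{\frac{g(w)-g(v)}{\ell}:v\preceq w,\ |w|=|v|+\ell\Bigr\}.
\]
For any two such $w,w'$ we have $d(\hat v,\hat w)=(1+\eps)\ell$ and $d(\hat w,\hat w')\le2\eps\ell$. Therefore $A(v,\ell)$ is a nonempty weak$^*$ compact subset of $K_0$ with
\begin{equation}\label{eq:diam}
\diam A(v,\ell)\le2\eps .
\end{equation}
We obtain a contradiction by showing that, for every $\alpha$, the set $K_\alpha$ meets $A(v,\ell)$ for all admissible $(v,\ell)$. This holds for $\alpha=0$, and it passes to limit ordinals by compactness.

Assume that it holds for $\alpha$, and let $(v,\ell)$ be admissible. Choose $\xi\in K_\alpha\cap A(v,\ell/2)$ and a net $(w_i)$ with $v\preceq w_i$, $|w_i|=|v|+\ell/2$, and
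\[
\xi_i:=\frac{g(w_i)-g(v)}{\ell/2}\xrightarrow{\ w^*\ }\xi .
\]
Each $(w_i,\ell/2)$ is admissible, so we can choose $\zeta_i\in K_\alpha\cap A(w_i,\ell/2)$. After passing to a subnet, $(\zeta_i)$ has a weak$^*$ limit $\zeta$.

Fix $i$. Let $u\succeq w_i$ satisfy $|u|=|v|+\ell$, and put $\chi=(g(u)-g(w_i))/(\ell/2)$. Then $\frac12(\xi_i+\chi)=(g(u)-g(v))/\ell\in A(v,\ell)$. Such vectors $\chi$ are weak$^*$ dense in $A(w_i,\ell/2)$, so $\frac12(\xi_i+\zeta_i)\in A(v,\ell)$. Taking the limit in $i$ gives
\[
\tfrac12(\xi+\zeta)\in A(v,\ell).
\]
Next, testing on the function $(s,w)\mapsto|w_i|-\bigl|s-|w_i|\bigr|$ shows that $\|2\delta_{\hat w_i}-\delta_{\hat v}-\delta_{\hat u}\|\ge\ell$. Hence $\|\xi_i-\chi\|\ge2c$, and by \eqref{eq:diam},
\[
\|\xi-\zeta_i\|\ge\|\xi_i-\chi\|-\|\xi-\xi_i\|-\|\chi-\zeta_i\|\ge\theta .
\]
Thus $\frac12(\xi+\zeta_i)\in K_{\alpha+1}$ for all $i$, and so $\frac12(\xi+\zeta)\in K_{\alpha+1}$. This completes the induction.
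\end{proof}

We turn to the projection. Fix finite subtrees $V_1\subset V_2\subset\cdots$ with union $V$, and let $\pi_n(w)$ be the longest initial segment of $w$ that belongs to $V_n$. For $v\in V$, let $\mu_v\colon\R\to\F(M_\eps)$ be the continuous map that equals $\delta_{(s,v)}$ at each $s\in S(|v|)$, is affine on the bounded components of $\R\setminus S(|v|)$, and is constant on the two unbounded ones. It is $1$-Lipschitz.

\begin{lem}\label{lem:Rn}
There are linear contractions $R_n$ on $\F(M_\eps)$ such that
\[
R_n\delta_{(s,w)}=\mu_{\pi_n(w)}(s)\qquad\text{for all }(s,w)\in N .
\]
They converge strongly to the identity.
\end{lem}

\begin{proof}
The right-hand side vanishes at the base point, and we check that it is $1$-Lipschitz on $N$. Let $(s,w),(s',w')\in N$, and put $v=\pi_n(w)$ and $v'=\pi_n(w')$. If $v=v'$, then $\|\mu_v(s)-\mu_{v'}(s')\|\le|s-s'|$.

If $v\neq v'$, then $w\wedge w'\in V_n$. Hence $w\wedge w'=v\wedge v'$ and
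\[
\rho(w,w')=\rho(w,v)+\rho(v,v')+\rho(v',w').
\]
By Lemma~\ref{lem:Sigma}~\ref{S:b}, there are $t\in S(|v|)$ and $t'\in S(|v'|)$ with $|s-t|\le\frac\eps2\rho(w,v)$ and $|s'-t'|\le\frac\eps2\rho(w',v')$. Then
\begin{align*}
\|\mu_v(s)-\mu_{v'}(s')\|
&\le|s-t|+d\bigl((t,v),(t',v')\bigr)+|t'-s'|\\
&\le|s-s'|+2|s-t|+\eps\rho(v,v')+2|t'-s'|\\
&\le|s-s'|+\eps\rho(w,w').
\end{align*}
So $R_n$ exists and is a contraction. It fixes $\delta_{(s,w)}$ as soon as $w\in V_n$, which gives the last assertion.
\end{proof}

\begin{prop}\label{prop:compl}
The space $\F(M_\eps)$ is $1$-complemented in its bidual.
\end{prop}

\begin{proof}
Fix a free ultrafilter $\mathcal U$ on $\N$, and define a linear contraction $R$ on $\F(M_\eps)^{**}$ by
\[
(Rz)(f)=\lim_{n\to\mathcal U}z(R_n^*f),\qquad f\in\Lip_0(M_\eps).
\]
By Lemma~\ref{lem:Rn}, $R$ is the identity on $\F(M_\eps)$. In view of Lemmas~\ref{lem:tightproj} and~\ref{lem:p1u}, it suffices to show that $R$ takes values in $\mathcal T(M_\eps)$.

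Let $\|z\|\le1$ and $\eta>0$. Put $\widetilde N=\{(x,y)\in N^2:x\ne y\}$. Taking difference quotients embeds $\Lip_0(M_\eps)$ isometrically into $\ell_\infty(\widetilde N)$. By the Hahn--Banach theorem, there is a finitely additive signed measure $m$ on all subsets of $\widetilde N$, of total variation at most $1$, such that
\[
z(f)=\int_{\widetilde N}\frac{f(x)-f(y)}{d(x,y)}\,dm(x,y),\qquad f\in\Lip_0(M_\eps).
\]
Let $p\colon N\to V$ be the second coordinate. For $B\subset V$, put
\[
\lambda(B)=|m|\{(x,y):p(x)\in B\}+|m|\{(x,y):p(y)\in B\}.
\]
Then $\lambda$ is positive and finitely additive, and $\lambda(V)\le2$.

We construct a totally bounded subtree $C$ such that
\begin{equation}\label{eq:tight}
\lambda\{w:\pi_n(w)\notin C\}\le\eta\qquad\text{for all }n.
\end{equation}
Write $[v]=\{w:v\preceq w\}$, and for $v\ne\emptyset$ let $v^-$ be $v$ with its last entry removed. For $j\in\N$, let
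\[
E_j=\bigl\{v\ne\emptyset:\lfloor j|v|\rfloor>\lfloor j|v^-|\rfloor\bigr\}.
\]
Each $w\in V$ has at most $j$ initial segments in $E_j$. So every finite partial sum of $\sum_{v\in E_j}\lambda([v])$ is at most $2j$. Choose a finite set $F_j\subset E_j$ with $\sum_{v\in E_j\setminus F_j}\lambda([v])\le2^{-j}\eta$, and put
\[
E=\bigcup_{j}(E_j\setminus F_j),\qquad C=V\setminus\bigcup_{v\in E}[v].
\]
Then $C$ is a subtree. If $w\in C$ and $v$ is the longest initial segment of $w$ in $E_j\cup\{\emptyset\}$, then $v\in F_j\cup\{\emptyset\}$ and $\rho(v,w)<1/j$. Hence $C$ is totally bounded. If $\pi_n(w)\notin C$, then $w\in[v]$ for some $v$ in the \emph{finite} set $E\cap V_n$. Finite additivity now gives \eqref{eq:tight}.

The closure $K$ of $p^{-1}(C)$ in $M_\eps$ is compact and contains the base point. Let $f\in\Lip_0(M_\eps)$ vanish on $K$. Then $R_n^*f$ vanishes at every $x\in N$ with $\pi_n(p(x))\in C$. By \eqref{eq:tight}, its difference quotients vanish outside a set of $|m|$-measure at most $\eta$, so $|z(R_n^*f)|\le\eta\|f\|$. Thus the restriction of $Rz$ to $\F(K)^\perp$ has norm at most $\eta$, that is,
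\[
\dist\bigl(Rz,\F(K)^{\perp\perp}\bigr)\le\eta .
\]
Since $\eta$ was arbitrary, $Rz\in\mathcal T(M_\eps)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:quant}, and with it that of the Main theorem.

\section{Dual Lipschitz-free spaces with natural preduals}\label{sec:dual}

The proof of Theorem~\ref{thm:natural} rests on the following approximation result.

\begin{prop}\label{prop:flat}
Let $(M,d)$ be bounded and purely $1$-unrectifiable, and let $\tau$ be a compact Hausdorff topology on $M$ for which $d$ is lower semicontinuous. Then every $\tau$-continuous $1$-Lipschitz function on $M$ is a uniform limit of $\tau$-continuous $1$-Lipschitz functions that are uniformly locally flat.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:natural}]
\ref{nat:i}$\Rightarrow$\ref{nat:ii}. The weak$^*$ topology makes $\{\delta_x:x\in M\}$ compact, and the norm is weak$^*$ lower semicontinuous. As a separable dual, $\F(M)$ has the RNP, so $M$ is purely $1$-unrectifiable by Theorem~\ref{thm:AGPP}.

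\ref{nat:ii}$\Rightarrow$\ref{nat:i}. Let $Y$ be the space of $\tau$-continuous functions in $\lip_0^u(M)$. It is closed because $M$ is bounded. By Theorem~\ref{thm:Mat} and Proposition~\ref{prop:flat}, every function in $B_{\Lip_0(M)}$ can be approximated on any finite set by elements of $B_Y$. So $Y$ is norming for $\F(M)$.

Let $f\in Y$ have norm one, and choose $x_n\ne y_n$ with $(f(x_n)-f(y_n))/d(x_n,y_n)\to1$. By flatness, we may assume that $d(x_n,y_n)\to a>0$. A $\tau$-cluster point $(x,y)$ of these pairs satisfies $f(x)-f(y)=a\ge d(x,y)$. Hence $x\neq y$ and $f$ attains its norm. By Theorem~\ref{thm:PP}, $Y^*=\F(M)$. Finally, $x\mapsto\delta_x$ is $\tau$-to-weak$^*$ continuous, so its image is weak$^*$ compact and $Y$ is natural.
\end{proof}

In the next three lemmas, $M$, $d$, and $\tau$ are as in Proposition~\ref{prop:flat}. We adapt the strategy used for compact spaces in \cite{AGPP}, which goes back to Bate \cite{Bate}: short steps are made cheaper, and a limit of chains shows that little is saved by using them. Here the limit is taken in $\tau$, and we have to preserve lower semicontinuity.

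For $r>0$, let the \emph{cost} of a step from $x$ to $y$ be $d(x,y)/2$ if $d(x,y)\le r$, and $d(x,y)$ otherwise. Let $d^{(r)}(x,y)$ be the infimum of the total costs of finite chains from $x$ to $y$. Then $d^{(r)}$ is a metric, $d/2\le d^{(r)}\le d$, and
\begin{equation}\label{eq:half}
d^{(r)}(x,y)=d(x,y)/2\qquad\text{if }d(x,y)\le r .
\end{equation}

\begin{lem}\label{lem:lsc}
The metric $d^{(r)}$ is lower semicontinuous for $\tau$.
\end{lem}

\begin{proof}
Two consecutive steps of total length at most $r$ can be merged without increasing the cost. If no merger is possible, then any two consecutive steps cost more than $r/2$ together. Only chains of cost at most $\diam M$ matter. Allowing repeated points, we may therefore use chains with exactly $k$ steps, where $k$ depends only on $r$ and $\diam M$. The total cost is a lower semicontinuous function on the compact space $M^{k+1}$. Minimising over the intermediate points preserves lower semicontinuity.
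\end{proof}

\begin{lem}\label{lem:chain}
Let $f$ be $\tau$-continuous and $1$-Lipschitz, and let $\eta>0$. There is $r>0$ such that $f(x)-f(y)\le d^{(r)}(x,y)+\eta$ for all $x,y\in M$.
\end{lem}

\begin{proof}
Suppose not. Then for each $n$ there is a chain from some $x_n$ to some $y_n$ whose cost $c_n$, computed with $r=1/n$, satisfies
\begin{equation}\label{eq:cost}
f(x_n)-f(y_n)>c_n+\eta .
\end{equation}
Its length $L_n$ satisfies $\eta\le L_n\le2c_n\le2\diam M$. Parametrising the chain by length gives a finite set $A_n\subset[0,L_n]$ and a $1$-Lipschitz map $\gamma_n\colon A_n\to M$ with $\gamma_n(0)=x_n$ and $\gamma_n(L_n)=y_n$.

After passing to a subsequence, $L_n\to L>0$ and $A_n$ converges in the Hausdorff metric to a compact set $A$ with $\{0,L\}\subset A\subset[0,L]$. For each $t\in A$ choose $t_n\in A_n$ with $t_n\to t$, taking $t_n=0$ for $t=0$ and $t_n=L_n$ for $t=L$. Fix a free ultrafilter $\mathcal U$, and let $\gamma(t)$ be the $\tau$-limit of $\gamma_n(t_n)$ along $\mathcal U$. By lower semicontinuity, $\gamma\colon A\to M$ is $1$-Lipschitz.

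Since $M$ is purely $1$-unrectifiable, $f(\gamma(A))$ is Lebesgue null. Extend $f\circ\gamma$ affinely over the components of $[0,L]\setminus A$, and let $G$ be their total length. The range of the extension is an interval of measure at most $G$, so
\[
\lim_{n\to\mathcal U}\bigl(f(x_n)-f(y_n)\bigr)=f(\gamma(0))-f(\gamma(L))\le G .
\]
On the other hand, take finitely many disjoint nondegenerate compact intervals in $[0,L]\setminus A$. For large $n$ they lie in $[0,L_n]\setminus A_n$ and are longer than $1/n$. They are then covered by steps whose cost is their full length. Hence $G\le\liminf_nc_n$, contradicting \eqref{eq:cost}.
\end{proof}

\begin{lem}\label{lem:step}
Let $f$ be $\tau$-continuous and $1$-Lipschitz, and let $\eta>0$. There are $r>0$ and a $\tau$-continuous function $g$ that is $1$-Lipschitz for $d^{(r)}$ and satisfies $|f-g|\le\eta$.
\end{lem}

\begin{proof}
Take $r$ from Lemma~\ref{lem:chain}. On the compact space $M\times\{0,1\}$, let the distance between distinct points $(x,i)$ and $(y,j)$ be $d^{(r)}(x,y)$ if $i=j=0$, and $d^{(r)}(x,y)+\eta$ otherwise. This is a metric, and it is lower semicontinuous by Lemma~\ref{lem:lsc}. The function $(x,1)\mapsto f(x)$ is continuous and $1$-Lipschitz on $M\times\{1\}$. Extend it by Theorem~\ref{thm:Mat}, and let $g(x)$ be the value of the extension at $(x,0)$.
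\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $f_0$ be $\tau$-continuous and $1$-Lipschitz for $d_0=d$, and let $\eta>0$. Suppose that $d_k$ is a lower semicontinuous metric with $2^{-k}d\le d_k\le d$, and that $f_k$ is $\tau$-continuous and $1$-Lipschitz for $d_k$. The space $(M,d_k)$ is bounded and purely $1$-unrectifiable, so the preceding lemmas apply to it. They give $r_k>0$, a lower semicontinuous metric $d_{k+1}=d_k^{(r_k)}$, and a $\tau$-continuous function $f_{k+1}$ that is $1$-Lipschitz for $d_{k+1}$, with $|f_{k+1}-f_k|\le2^{-k-1}\eta$.

The uniform limit $g$ of $(f_k)$ is $\tau$-continuous and satisfies $|g-f_0|\le\eta$. Since the metrics decrease, $g$ is $1$-Lipschitz for every $d_k$. By \eqref{eq:half}, we have $d_k(x,y)=2^{-k}d(x,y)$ whenever $d(x,y)\le\min\{r_0,\dots,r_{k-1}\}$. So $g$ is uniformly locally flat.
\end{proof}

\section{Non-dual complemented subspaces of separable duals}\label{sec:complemented}

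In this section we prove Theorem~\ref{thm:complemented}. The closest earlier result is due to Cabello S\'anchez and Castillo \cite{CC}. They constructed a space that is not isomorphic to a dual, although it has a Hilbertian subspace whose quotient is a separable dual. Our space is likewise built around a reflexive subspace. The additional feature is the projection from the bidual, which we obtain by applying the James--Lindenstrauss construction \cite{Bellenot,Lind} twice, with different exponents. We first recall that construction, with proofs.

Let $1<p<\infty$, and let $E$ be a Banach space with finite-dimensional subspaces $\{0\}=E_0\subset E_1\subset\cdots$ whose union is dense. Let $J=J_p(E)$ be the Banach space of sequences $b=(b_k)_{k\ge0}$ with $b_k\in E_k$ and finite $p$-variation
\[
\|b\|=\sup_{k_0<\dots<k_m}\Bigl(\sum_{i=1}^m\|b_{k_i}-b_{k_{i-1}}\|^p\Bigr)^{1/p}.
\]
For $e\in E_k$, let $e\one_k$ be the sequence that is $0$ before place $k$ and $e$ from place $k$ on. Its norm is $\|e\|$. It follows that the \emph{limit map} $Lb=\lim_kb_k$ is a quotient map of $J$ onto $E$. Let $J_*\subset J^*$ be the closed span of the functionals $b\mapsto e^*(b_k)$, where $e^*\in E^*$ and $k\ge0$. Put
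\[
S_kb=(b_0,\dots,b_k,b_k,b_k,\dots),\qquad C_kb=(b_0,\dots,b_k,0,0,\dots).
\]
Then $\|S_k\|\le1$. Since $C_kb=S_kb-b_k\one_{k+1}$, also $\|C_k\|\le2$.

\begin{lem}\label{lem:J}
The space $J$ has the following properties:
\begin{enumerate}
\item\label{J:dual} $J$ is separable and $J=(J_*)^*$;
\item\label{J:norm} $\|\phi\|\le2\sup\{\phi(u):u\in B_J\text{ finitely supported}\}$ for all $\phi\in J_*$;
\item\label{J:upper} $\|\sum_iu_i\|\le2(\sum_i\|u_i\|^p)^{1/p}$ for disjointly supported $u_1,\dots,u_m\in J$;
\item\label{J:split} $J^*=J_*+L^*E^*$;
\item\label{J:null} if $p=2$, then every weakly null sequence in $J_*$ has a subsequence dominated by the unit vector basis of $\ell_2$.
\end{enumerate}
\end{lem}

\begin{proof}
The norm of $(S_{k'}-S_k)b$ is the $p$-variation of $b$ on $[k,k']$. Hence
\begin{equation}\label{eq:lower}
\sum_n\|(S_{k_{n+1}}-S_{k_n})b\|^p\le\|b\|^p\qquad\text{whenever }k_1<k_2<\cdots .
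\end{equation}

\ref{J:dual}. By \eqref{eq:lower}, $S_kb\to b$ in norm, so $J$ is separable. The ball $B_J$ is compact for coordinatewise convergence, which gives $J=(J_*)^*$.

\ref{J:norm}. This holds because $C_kb\to b$ weak$^*$.

\ref{J:upper}. At most two of the $u_i$ contribute to any one increment of their sum. So the $p$-th power of the norm of that increment is at most $2^{p-1}$ times the sum of the corresponding quantities for the $u_i$. Now add over the increments.

\ref{J:split}. Let $\phi\in J^*$. The sequence $(C_k^*\phi)$ in $J_*$ is Cauchy. Otherwise there would be a bounded disjointly supported sequence $(u_i)$ with $\inf_i\phi(u_i)>0$, contrary to \ref{J:upper}. Let $\psi\in J_*$ be its limit. If $Lb=0$, then $C_kb\to b$ in norm, so $\phi(b)=\psi(b)$. Thus $\phi-\psi\in(\ker L)^\perp=L^*E^*$.

\ref{J:null}. The operators $S_k^*$ have finite rank and converge strongly to the identity on $J_*$. So a weakly null sequence has a subsequence $(\phi_n)$ such that $\sum_n\|\phi_n-(S_{k_{n+1}}-S_{k_n})^*\phi_n\|<\infty$ for some $k_1<k_2<\cdots$. Apply \eqref{eq:lower} and the Cauchy--Schwarz inequality.
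\end{proof}

Let $H=\ell_3$, with basis projections $P_k$ and subspaces $H_k=P_kH$, where $P_0=0$. Let $W=J_2(H)$, with limit map $q\colon W\to H$ and subspaces $W_k=S_kW$. Using these subspaces, form $J_4(W)$.

\begin{defn}
Put
\[
Z=\{b\in J_4(W):qb_k=P_kqb_{k+1}\text{ for all }k\},\qquad X=\{\phi|_Z:\phi\in J_4(W)_*\}.
\]
Let $U\colon Z\to W$ be the restriction of the limit map, and let $Q=qU$.
\end{defn}

The subspace $Z$ is weak$^*$ closed. Hence $X$ is a separable closed subspace of $Z^*$ with $X^*=Z$, and the inclusion $X\subset Z^*$ is the canonical embedding of $X$ into $X^{**}$. For $b\in Z$ we have $P_kQb=qb_k$. So the coordinates of $Q$ belong to $X$, and therefore
\begin{equation}\label{eq:QX}
Q^*H^*\subset X .
\end{equation}
The same identity shows that $\ker Q=J_4(\ker q)$, formed with the subspaces $W_k\cap\ker q$.

\begin{lem}\label{lem:onto}
The operator $Q\colon Z\to H$ is onto.
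\end{lem}

\begin{proof}
Let $h\in H$ with $\|h\|<1$, and put $t(k)=\|P_kh\|^3\in[0,1)$. For $m,k\ge0$, let $a_m(k)$ be the least $j$ with $\lfloor2^mt(j)\rfloor=\lfloor2^mt(k)\rfloor$. Then $0=a_0(k)\le a_1(k)\le\dots\le k$. For fixed $k$ and large $m$ we have $t(a_m(k))=t(k)$, that is, $P_{a_m(k)}h=P_kh$. For $m\ge1$, define
\[
b^m_k=\bigl(P_{a_m(k)}h-P_{a_{m-1}(k)}h\bigr)\one_{a_m(k)}\in W_k .
\]
Then $\|b_k^m\|^3=t(a_m(k))-t(a_{m-1}(k))\le2^{-(m-1)}$. The vector $b^m_k$ depends on $k$ only through $\lfloor2^mt(k)\rfloor$, so it changes at most $2^m$ times as $k$ increases. Hence $b^m=(b^m_k)_k$ satisfies
\[
\|b^m\|_{J_4(W)}\le2^{m/4}\cdot2\cdot2^{-(m-1)/3}.
\]
Thus $b=\sum_mb^m$ converges in $J_4(W)$. By telescoping, $qb_k=P_kh$ for all $k$. So $b\in Z$ and $Qb=h$.
\end{proof}

\begin{lem}\label{lem:bidual}
We have $X^{**}=X\oplus U^*W_*$, and the associated projection onto $X$ has norm at most $3$. In particular, $X^{**}$ is separable.
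\end{lem}

\begin{proof}
By the Hahn--Banach theorem, two applications of Lemma~\ref{lem:J}~\ref{J:split}, and \eqref{eq:QX},
\[
Z^*=X+U^*W^*=X+U^*W_*+Q^*H^*=X+U^*W_* .
\]
Let $x\in X$ and $\phi\in W_*$, and let $w\in B_W$ be finitely supported. Then $qw=0$, so $w\one_k\in B_Z$ for large $k$. These vectors tend to $0$ weak$^*$, and $U(w\one_k)=w$. Therefore
\[
\|x+U^*\phi\|\ge\lim_k(x+U^*\phi)(w\one_k)=\phi(w).
\]
By Lemma~\ref{lem:J}~\ref{J:norm}, $\|U^*\phi\|\le\|\phi\|\le2\|x+U^*\phi\|$, and the result follows.
\end{proof}

\begin{lem}\label{lem:compact}
Every bounded operator from $W_*$ to $X$ is compact.
\end{lem}

\begin{proof}
Since $W_*$ has separable dual, an operator on $W_*$ is compact if it maps weakly null sequences to norm null sequences. By Lemma~\ref{lem:J}~\ref{J:null}, it is enough to show that a sequence $(x_n)$ in $X$ dominated by the basis of $\ell_2$ has a norm null subsequence. Note that $(x_n)$ is weakly null.

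We first show that $\|x_n|_{\ker Q}\|\to0$. Suppose not. These restrictions belong to $J_4(\ker q)_*$, and they tend to zero uniformly on the unit ball of the range of each $C_k$. By Lemma~\ref{lem:J}~\ref{J:norm} and a gliding hump argument, after passing to a subsequence there are $\eta>0$ and a bounded disjointly supported sequence $(u_n)$ in $\ker Q$ with $x_n(u_n)\ge\eta$. Averaging over signs $\sigma_n=\pm1$ and using Lemma~\ref{lem:J}~\ref{J:upper}, we get
\[
m\eta\le\mathbb E\Bigl\langle\sum_{n\le m}\sigma_nx_n,\sum_{n\le m}\sigma_nu_n\Bigr\rangle\le C\,m^{1/2}m^{1/4},
\]
with $C$ independent of $m$. This is impossible for large $m$.

By Lemma~\ref{lem:onto}, $Q^*$ is an isomorphism of $H^*=\ell_{3/2}$ onto $(\ker Q)^\perp$. So, after passing to a subsequence, there are $y_n\in\ell_{3/2}$ with $\sum_n\|x_n-Q^*y_n\|<\infty$. Then $(y_n)$ is also dominated by the basis of $\ell_2$. By Pitt's theorem, every operator from $\ell_2$ to $\ell_{3/2}$ is compact. Hence $y_n\to0$, and so $x_n\to0$.
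\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complemented}]
By Lemma~\ref{lem:bidual}, it remains to show that $X$ is not isomorphic to a dual. Suppose that it is. Then there is a closed subspace $Y$ of $X^*=Z$ such that the restriction map $R\colon Z^*\to Y^*$ takes $X$ isomorphically onto $Y^*$.

The operator $T=RU^*\colon W^*\to Y^*$ is the adjoint of $U|_Y$, so it is weak$^*$ continuous. By Lemma~\ref{lem:compact}, $T(B_{W_*})$ is relatively norm compact. Since $B_{W_*}$ is weak$^*$ dense in $B_{W^*}$, the operator $T$ is compact. However, by \eqref{eq:QX} and Lemma~\ref{lem:onto}, $Tq^*=RQ^*$ is an isomorphic embedding of $\ell_{3/2}$ into $Y^*$. This is a contradiction.
\end{proof}

\begin{cor}
The space $X$ is complemented in its bidual, but it is not $1$-complemented in its bidual under any equivalent norm.
\end{cor}

\begin{proof}
We use a standard argument, cf.~\cite{Godefroy}. Suppose that $P\colon X^{**}\to X$ is a projection of norm one for some equivalent norm. Since $X^*$ is separable, this norm is Fr\'echet differentiable on a dense subset of the unit sphere. If $f$ is the derivative at such a point $x$, then $f$ is also the derivative of the bidual norm at $x$. The functional $f\circ P$ has norm one and takes the value $1$ at $x$, so $f\circ P=f$ on $X^{**}$.

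Let $Y$ be the closed span of these derivatives. Then $\ker P\subset Y^\perp$ and $Y^\perp\cap X=\{0\}$, so $\ker P=Y^\perp$. Thus $X$ is isomorphic to $X^{**}/Y^\perp=Y^*$, contrary to Theorem~\ref{thm:complemented}.
\end{proof}

\end{document}
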